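# Spectrogram zeros determine the signal: reconstruction and rigidity for non-Gaussian windows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the zeros of the spectrogram of a finite-energy signal in white noise almost surely determine the noisy signal, up to a constant factor. This holds for every Schwartz window that decays exponentially in time or in frequency. Any invariant ergodic subset of the zeros with intensity above the Nyquist density already suffices. We also prove a dichotomy: Gaussian windows give zeros that are hyperuniform and not maximally rigid, whereas all other such windows give zeros that are maximally rigid and not hyperuniform. The proofs replace complex analysis by entropy and von Neumann dimension.

## 1. Introduction

For $z=(x,\omega)\in\mathbb R^2$ put $\pi(z)f(t)=e^{2\pi i\omega t}f(t-x)$. A *window* is a Schwartz function $g$ with $\|g\|_2=1$. It is *Gaussian* if it is the exponential of a complex quadratic polynomial. The short-time Fourier transform of $f\in\mathcal S'$ is
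$$Vf(z)=\langle f,\pi(z)g\rangle .$$
The spectrogram of $f$ is $|Vf|^2$, and $Z(f)$ denotes its zero set. Let $\xi$ be complex white noise, so that $\langle\xi,\varphi\rangle\sim N_{\mathbb C}(0,\|\varphi\|_2^2)$. Write $F=V\xi$ and $Z=Z(\xi)$.

Flandrin [Fl] proposed to process noisy signals through the zeros of their spectrograms. The justification is Hadamard's factorization theorem. For a Gaussian window, $Vf$ is an entire function up to a nonvanishing factor, so its zeros essentially determine it. In that case $Z$ is the zero set of the planar Gaussian analytic function [BFC]. Bardenet and Hardy [BH] extended this correspondence to other holomorphic transforms. They end by asking how much survives without analyticity, which is lost for every non-Gaussian window [AB].

### Previous results

For Gaussian windows, $Z$ is hyperuniform: the variance of the number of zeros in a large disc is of smaller order than the area [FH]. Ghosh and Peres [GP] showed that the zeros outside a disc determine the number and the sum of the zeros inside, and nothing more.

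For general windows, Haimi, Koliander and Romero [HKR, in particular Theorems 1.9, 1.11 and Corollary 1.13] proved the following facts, which we use.

* Almost surely the real differential $dF(z)$ is invertible at every zero.
* $Z$ has a finite constant intensity $\rho\ge1$, and $\rho=1$ exactly when $g$ is Gaussian.
* The zeros with the two signs of $\det dF$ have intensities $(\rho\pm1)/2$.

Feldheim, Haimi, Koliander and Romero [FHKR] showed that the signed count of zeros is always hyperuniform. They disproved hyperuniformity of $Z$ for the Hermite window $h_1$, and by computer algebra for $h_2,\dots,h_5$. Pair correlations for Hermite windows are computed in [AS, BMPN].

To my knowledge, it was not known for any non-Gaussian window whether the zeros determine the signal.

### New results

Call a window *admissible* if $g$ or $\hat g$ is $O(e^{-c|t|})$ for some $c>0$. This includes all Hermite functions, the hyperbolic secant, and all compactly supported or band-limited Schwartz windows.

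**Theorem A.** *Let $g$ be admissible. There is a Borel map $\operatorname{Rec}$ from locally finite subsets of $\mathbb R^2$ to $\mathcal S'$ with the following property. For every $f\in L^2(\mathbb R)$ and $\sigma>0$, the noisy signal $y=f+\sigma\xi$ almost surely satisfies*
$$\operatorname{Rec}(Z(y))=e^{i\theta}\,y/\sigma\quad\text{for some }\theta\in\mathbb R .$$

Thus, for known $\sigma$, every statistic that ignores the global phase is a function of the zeros. Examples are the whole spectrogram and the matched filter $|\langle y,f\rangle|$.

A *selection* is a random subset $Y\subset Z$ such that the law of $(\xi,Y)$ is invariant under all maps $(\xi,Y)\mapsto(\pi(z)\xi,Y+z)$, and ergodic under each of the two maps given by $z=(1,0)$ and $z=(0,1)$. White noise is mixing under these two maps. So $Z$, its independent thinnings, and the zeros of a given sign are all selections. We say that a random set *determines $\xi$* if some unimodular multiple of $\xi$ is almost surely a Borel function of that set.

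**Theorem B.** *Let $g$ be admissible and let $Y$ be a selection of intensity $\lambda$.*

1. *If $\lambda\ge1$, the system $\{\pi(z)g:z\in Y\}$ is almost surely complete in $L^2(\mathbb R)$. If $\lambda<1$, its closed span almost surely has infinite codimension.*
2. *If $\lambda>1$, then $Y$ determines $\xi$.*

For example, when $g=h_1$, the zeros of the majority sign have intensity $4/3$. They are the saddle points of the Gaussian-window spectrogram [FHKR, BMPN]. So these saddle points alone determine the planar Gaussian analytic function up to a phase.

**Theorem C.** *Let $g$ be a non-Gaussian window.*

1. *If $g$ is admissible, then $Z\setminus A$ determines $\xi$ for every bounded Borel set $A$. In particular $Z$ is maximally rigid, meaning that $Z\setminus A$ determines $Z\cap A$.*
2. *Whether or not $g$ is admissible, $\liminf_{r\to\infty}r^{-2}\operatorname{Var}\#\{z\in Z:|z|\le r\}>0$.*

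With [FH, GP], this gives for admissible windows
$$Z\text{ is hyperuniform}\iff g\text{ is Gaussian}\iff Z\text{ is not maximally rigid}.$$
Other maximally rigid processes that are not hyperuniform appear in [KL, Bj].

The reconstruction statements are almost sure statements. No claim is made about numerical stability.

### Method

Suppose a second stationary field $G=V\eta$ vanishes on $Y$. An entropy argument shows that this constraint can be differentiated, although $\eta$ need not depend smoothly on $\xi$ (§3). It follows that the matrices $dG\,dF^{-1}$ act as multipliers on the space of samples on $Y$ (§4). Above the Nyquist density this space is irreducible (§5). Hence, after a multiple of $F$ is subtracted, $G$ either vanishes or is a mirror image of $F$. A winding number excludes the second case (§6). Theorem C(2) has an independent proof (§7).

Lemma 1 is an analogue of Jung's rank theorem for free entropy [Ju], for the information dimension rate of [GK]. Section 5 is modelled on the classical trisecant lemma. The use of von Neumann dimension for Gabor systems goes back to Rieffel [Ri].

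## 2. Preliminaries

In §§2–6 the window is admissible. The Fourier transform preserves white noise and rotates the plane by a right angle, so we may assume $|g(t)|\le Ce^{-c|t|}$. Interpolation on unit intervals with the bound on $g^{(2k)}$ gives $|g^{(k)}(t)|\le C_ke^{-c|t|/2}$. Therefore $\omega\mapsto\pi(x,\omega)g$ extends to a holomorphic $\mathcal S$-valued map on a strip. It follows that **$Vf$ is real-analytic on every vertical line**, for every $f\in\mathcal S'$.

A function is *flat* at a point if it vanishes there together with all its derivatives.

The operators $\pi(n)$, $n\in\mathbb Z^2$, form a unitary representation, and
$$V(\pi(n)f)(z+n)=e^{-2\pi in_1\omega}\,Vf(z).\tag{1}$$
A family of random distributions and sets is *stationary* if its joint law is invariant under $\mathbb Z^2$, acting by $\pi(n)$ on distributions and by translation on sets.

### Coordinates

Choose a real $\varphi_0\in C_c^\infty(0,1)$ with $\sum_k\varphi_0(t-k/2)^2=1$, and put $\varphi_1=\varphi_0(\cdot-1/2)$. Then $\|\varphi_j\|_2^2=1/2$. By Parseval's identity,
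$$Uf=(\langle f,\pi(n)\varphi_j\rangle)_{n\in\mathbb Z^2,\ j=0,1}$$
is an isometry $L^2\to\ell^2(\mathbb Z^2;\mathbb R^4)$. It turns $\pi(n)$ into the shift $S_n$.

Let $B_d$ be the Hilbert space of sequences $u:\mathbb Z^2\to\mathbb R^d$ with
$$\|u\|_{B_d}^2=\sum_n(1+|n|)^{-3}|u_n|^2<\infty .$$
The projection $UU^*$ is a convolution with a rapidly decreasing kernel, so it is bounded on $B_4$. Hence $\mathcal B=\{f\in\mathcal S':Uf\in B_4\}$ is a separable Hilbert space, and $U^*:B_4\to\mathcal B$ is a bounded left inverse of $U$. White noise is a Gaussian element of $\mathcal B$. The map $(f,z)\mapsto Vf(z)$ is smooth on $\mathcal B\times\mathbb R^2$.

By the implicit function theorem and separability, all nondegenerate zeros of all transforms $Vf$, $f\in\mathcal B$, are given by countably many smooth *branches* $\zeta$, each defined on an open subset of $\mathcal B$. If $z=\zeta(\xi)$, then
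$$D\zeta(\xi)h=-dF(z)^{-1}Vh(z).\tag{2}$$

### Dimension

Fix a probability space with a measure-preserving $\mathbb Z^2$-action. A *module* is a measurable, equivariant, random closed **real** subspace of $\ell^2(\mathbb Z^2\times\mathbb N;\mathbb R)$. For a bounded equivariant random operator $A\ge0$, put
$$\tau(A)=\mathbb E\sum_j\langle Ae_{0,j},e_{0,j}\rangle .$$
Stationarity shows that $\tau$ is faithful and that $\tau(A^*A)=\tau(AA^*)$ for every bounded equivariant $A$. Define $\dim W=\tau(P_W)$, where $P_W$ is the orthogonal projection onto $W$.

This von Neumann dimension is additive on orthogonal sums and continuous along increasing sequences. Nested modules of the same finite dimension agree almost surely. Polar decomposition gives the rank–nullity formula
$$\dim W=\dim(W\cap\ker A)+\dim\overline{AW}.$$

Through $U$, the space $L^2$ is a module of dimension $2$. If $Y$ is a stationary set with $\lambda=\mathbb E\#(Y\cap[0,1)^2)<\infty$, then the complex space $\ell^2(Y)$ is a module of dimension $2\lambda$. Here we enumerate the points in each cell $n+[0,1)^2$ lexicographically and multiply the coordinate at $(x,\omega)$ by $e^{2\pi in_1\omega}$. By (1), this makes $f\mapsto Vf|_Y$ equivariant. Put
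$$K_Y=\{f\in L^2:Vf|_Y=0\},\qquad R_Y=\overline{\{Vf|_Y:f\in\mathcal S\}}\subset\ell^2(Y).$$

The sampling map may be unbounded on $L^2$, but it still satisfies rank–nullity:

**(R)** *Let $W\subset(L^2)^j$ be a module. The square-summable sample sequences of elements of $W$ lie in $R_Y^j$. Their closure has dimension $\dim W-\dim(W\cap K_Y^j)$.*

To see this, consider the closed graph $\Gamma=\{(f,Vf|_Y):f\in L^2,\ Vf|_Y\in\ell^2\}$. Both $\Gamma$ and the closure of its Schwartz part project injectively onto dense subspaces of $L^2$. So both have dimension $2$, and they coincide. The part of $\Gamma^j$ lying over $W$ is the kernel of a map with dense range in $W^\perp$, so it has dimension $\dim W$. Now apply rank–nullity to its second coordinate.

In particular,
$$\dim K_Y+\dim R_Y=2.\tag{3}$$

### Blocks

Let $P(z,w)$ be the complex matrix of the orthogonal projection onto $R_Y$. Join $z$ and $w$ when $P(z,w)\ne0$. The connected components of this graph are the *blocks* of $Y$. A block is *nontrivial* if it has at least two points. The construction commutes with all translations of the plane.

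If $Y_1$ is a union of blocks, then $R_Y=R_{Y_1}\oplus R_{Y\setminus Y_1}$, and the blocks of $Y_1$ are the blocks of $Y$ that it contains. Since $P(z,z)>0$ for every $z$, all blocks are trivial exactly when $R_Y=\ell^2(Y)$.

## 3. Differentiating a stationary constraint

Let $X=(X_n)_{n\in\mathbb Z^2}$ be a stationary $\mathbb R^d$-valued process with $\mathbb E|X_0|^2<\infty$. Then $X\in B_d$ almost surely. Let $I(\varepsilon)<\infty$ be the Shannon entropy per site of the coordinatewise integer part $\lfloor X/\varepsilon\rfloor$, and put
$$\mathfrak d(X)=\liminf_{\varepsilon\to0}\frac{I(\varepsilon)}{\log(1/\varepsilon)} .$$

**Lemma 1.** *Let $\Phi_1,\Phi_2,\dots$ be real $C^1$ functions on open subsets of $B_d$, with zero sets $\Sigma_i$. Let $N\subset\ell^2(\mathbb Z^2;\mathbb R^d)$ be the closed span of the $\ell^2$-gradients of $\Phi_i\circ S_n$ at $X$, over all $(i,n)$ with $S_nX\in\Sigma_i$. Then $\mathfrak d(X)\le\dim N^\perp$.*

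*Proof.* Fix $\delta>0$. Given compact sets $C_i\subset\Sigma_i$ for $i\le m$, and $u\in B_d$, define
$$(\Lambda_uv)_{n,i}=\mathbf 1_{C_i}(S_{-n}u)\,D\Phi_i(S_{-n}u)\,S_{-n}v .$$
The derivatives are bounded on the $C_i$, and $\sum_n\|S_{-n}v\|_{B_d}^2=C\|v\|_2^2$. So the operators $\Lambda_u$ are uniformly bounded between the $\ell^2$ spaces.

Let $\Pi_u$ be the spectral projection of $\Lambda_u^*\Lambda_u$ for $[s^2,\infty)$. By inner regularity of the law of $X$ and continuity of dimension, we can choose $m$, the $C_i$ and $s>0$ so that
$$\tau(\Pi_X)\ge\dim N-\delta .$$

The *data* of $u$ consist of the whole sequence $\lfloor u/\varepsilon\rfloor$ and all the indicators $\mathbf 1_{C_i}(S_{-n}u)$. Fix $J>1$ and a large square $Q\subset\mathbb Z^2$. We count the possible values of $\lfloor Ju'/\varepsilon\rfloor$ on $Q$, as $u'$ ranges over the sequences with the same data as $u$.

Put $v=(u'-u)/\varepsilon$. Its coordinates lie in $(-1,1)$, so all shifts of $u'-u$ have $B_d$-norm $O(\varepsilon)$. Since $\Phi_i$ vanishes on the compact set $C_i$, Taylor's formula gives
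$$|(\Lambda_uv)_{n,i}|\le\gamma(\varepsilon),$$
where $\gamma(\varepsilon)\to0$ as $\varepsilon\to0$, uniformly in $u,u',n,i$. For $v_Q=\mathbf 1_Qv$ this yields
$$s^2\|\Pi_uv_Q\|_2^2\le\|\Lambda_uv_Q\|_2^2\le2m\gamma(\varepsilon)^2|Q|+C\sum_{n\in Q,\ n'\notin Q}(1+|n-n'|)^{-3}.$$
The last sum is $o(|Q|)$.

Let $E_u\subset\mathbb R^{d|Q|}$ be spanned by the eigenvectors of $\mathbf 1_Q\Pi_u\mathbf 1_Q$ with eigenvalue below $\delta$, and let $r_u$ be its ordinary dimension. All eigenvalues lie in $[0,1]$, and the expected trace at $u=X$ is $\tau(\Pi_X)|Q|$. Hence
$$\mathbb E\,r_X\le(\dim N^\perp+\delta+d\delta)\,|Q| .$$
For all small $\varepsilon$ and large $Q$,
$$\operatorname{dist}(v_Q,E_u)\le\delta^{-1/2}\|\Pi_uv_Q\|_2\le\sqrt{|Q|}/J .$$

Also $\|v_Q\|_2\le\sqrt{d|Q|}$. The possible vectors $v_Q$ are therefore covered by $(3J\sqrt d)^{r_u}$ balls of radius $2\sqrt{|Q|}/J$. By a volume estimate, each such ball meets at most $e^{c_d|Q|}$ cubes of a grid of side $1/J$, where $c_d$ depends only on $d$. After enlarging $c_d$, the number of possible values is at most $e^{c_d|Q|}J^{r_u}$.

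The conditional entropy of $\lfloor JX/\varepsilon\rfloor$ on $Q$, given the data of $X$, is thus at most $c_d|Q|+\mathbb E\,r_X\log J$.

For jointly stationary processes $\alpha,\beta$ with finite one-site entropy, the entropy per site of $\alpha$ is at most that of $\beta$ plus $H(\alpha_Q\mid\beta)/|Q|$. (Approximate the conditioning by a finite window, and tile a larger square by translates of $Q$.) So for all small $\varepsilon$,
$$I(\varepsilon/J)\le I(\varepsilon)+m\log2+c_d+(\dim N^\perp+\delta+d\delta)\log J .$$
Iterating gives
$$\mathfrak d(X)\le\dim N^\perp+\delta+d\delta+\frac{m\log2+c_d}{\log J}.$$
Let $J\to\infty$, and then $\delta\to0$. ∎

Now let $(\xi,\eta,Y)$ be stationary, where $Y\subset Z$ and $\mathbb E\|\eta\|_{\mathcal B}^2<\infty$. Suppose that $G=V\eta$ vanishes on $Y$. For $z\in Y$ write
$$dG(z)\,dF(z)^{-1}u=a_zu+b_z\bar u\qquad(u\in\mathbb C).$$
By (2), the linearization of the constraint $G|_Y=0$ defines the module
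$$T=\{(h,k)\in L^2\oplus L^2:\ Vk=a\,Vh+b\,\overline{Vh}\ \text{ on }Y\}.$$

**Proposition 2.** *Assume that, conditionally on $(\xi,Y)$, $\eta$ is a standard complex Gaussian on $K_Y$. Alternatively, assume that $K_Y=0$ almost surely, with no further condition on $\eta$. Then:*

1. *$\dim T=2+\dim K_Y$, and the first coordinates of $T$ are almost surely dense in $L^2$.*
2. *Let $\Phi$ be a $C^1$ function on an open subset of $\mathcal B^2$. Almost surely on the event $\Phi(\xi,\eta)=0$, the derivative $D\Phi(\xi,\eta)$ vanishes on $T$.*

A standard Gaussian on $K_Y$ is a series $\sum\gamma_je_j$, with $(e_j)$ an orthonormal basis of $K_Y$ and $\gamma_j$ independent $N_{\mathbb C}(0,1)$. It converges in $\mathcal B$ because the inclusion $L^2\subset\mathcal B$ is Hilbert–Schmidt.

*Proof.* Let $X=(U\xi,U\eta)$. We first show that $\mathfrak d(X)\ge2+\dim K_Y$.

Consider a Gaussian vector in $\mathbb R^{4|Q|}$ with covariance $\frac12\mathbf 1_Q\Pi\mathbf 1_Q$, where $\Pi$ is an orthogonal projection. Let $r$ be the number of eigenvalues of $\mathbf 1_Q\Pi\mathbf 1_Q$ that are at least $\delta$. Then $r\ge\operatorname{tr}(\mathbf 1_Q\Pi\mathbf 1_Q)-4\delta|Q|$. A cube of side $\varepsilon$ lies in a ball of radius $\varepsilon\sqrt{|Q|}$. Projecting on the $r$ eigenvectors shows that its probability is at most
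$$\frac{(\varepsilon^2|Q|/\delta)^{r/2}}{\Gamma(r/2+1)}\le(\varepsilon/\sqrt\delta)^r e^{|Q|}.$$
So the quantized vector has entropy at least $r\log(\sqrt\delta/\varepsilon)-|Q|$.

Apply this to $U\xi$ and, in the Gaussian case, to $U\eta$ conditionally on $(\xi,Y)$. The chain rule gives $\mathfrak d(X)\ge2+\dim K_Y-8\delta$ for every $\delta>0$.

Next apply Lemma 1, transferring functions from $\mathcal B^2$ to $B_8$ by $U^*$. Use the real and imaginary parts of the following functions:

* the coordinates of $u-UU^*u$, for each of the two components;
* the maps $(f,f')\mapsto Vf'(\zeta(f))$, for all branches $\zeta$;
* the function $\Phi$.

The first two families force $N^\perp\subset UT$. The kernel of the first coordinate on $T$ is $0\oplus K_Y$. Therefore
$$2+\dim K_Y\le\mathfrak d(X)\le\dim N^\perp\le\dim T\le2+\dim K_Y .$$
Equality holds throughout. With rank–nullity this proves (1). It also gives $N^\perp=UT$, which proves (2). ∎

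## 4. Multipliers

**Lemma 3.** *Under the hypotheses of Proposition 2, $a_z$ and $|b_z|$ are almost surely constant on each block of $Y$.*

*Proof.* Write $K=K_Y$ and $R=R_Y$. The elements of $T\oplus T$ of the form $((h,k),(ih,k'))$ make up a module of dimension at least $2\dim T-2=2+2\dim K$. Send such an element to
$$\Big(h,\ \frac{k-ik'}2,\ \frac{k+ik'}2\Big).$$
This map is injective, and the samples of the image on $Y$ are $(Vh,\,aVh,\,b\overline{Vh})$. By (R) and (3), the module of triples $(r,ar,b\bar r)$ lying in $R^3$ has dimension at least
$$2+2\dim K-3\dim K=\dim R .$$

Put $c=(1+|a|^2+|b|^2)^{-1/2}$. Define bounded real-linear operators on $\ell^2(Y)$ by
$$s_0u=cu,\qquad s_1u=acu,\qquad s_2u=bc\bar u .$$
They satisfy $\sum s_j^*s_j=\sum s_js_j^*=1$. The map $u\mapsto(s_0u,s_1u,s_2u)$ is an isometry from
$$W=\{u:s_ju\in R\text{ for }j=0,1,2\}$$
onto the module of triples above. So $\dim W\ge\dim R$.

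Let $P$ and $P'$ be the projections onto $R$ and $W$. The operator $\sum s_jP's_j^*$ is a positive contraction with range in $R$, so it is at most $P$. Its trace is $\tau(P')\ge\tau(P)$. Hence it equals $P$, and
$$\sum s_j(1-P')s_j^*=1-P .$$
This gives $Ps_j(1-P')=0$. Also $(1-P)s_jP'=0$, by the definition of $W$. Thus $Ps_j=s_jP'$ for each $j$.

Since $s_0$ is self-adjoint, $Ps_0^2=s_0P's_0=s_0^2P$. Since $s_0$ is positive and injective, $P$ commutes with $s_0$, and $P'=P$. So $P$ commutes with multiplication by $c$ and by $ac$. These two functions therefore take the same values at $z$ and $w$ whenever $P(z,w)\ne0$. Together they determine $a$ and $|b|$. ∎

**Lemma 4.** *Under the hypotheses of Proposition 2, if $dG=0$ on $Y$ almost surely, then $G$ is flat on $Y$ almost surely.*

*Proof.* Here $T\supset L^2\oplus0$. Suppose all derivatives of $G$ of order $m$ vanish on $Y$. Apply Proposition 2(2) to $\Phi(f,f')=(\partial^\alpha Vf')(\zeta(f))$ with $|\alpha|=m$, in the direction $(h,0)$. We obtain
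$$d(\partial^\alpha G)(z)\,dF(z)^{-1}Vh(z)=0\qquad(z\in Y,\ h\in L^2).$$
Since $Vh(z)$ is arbitrary, all derivatives of order $m+1$ vanish on $Y$. ∎

## 5. Completeness and irreducibility

**Lemma 5.** *Almost surely, every finite subset of $\{\pi(z)g:z\in Z\}$ is linearly independent.*

*Proof.* Any two of these vectors are independent, because $\pi(z)$ has no eigenvector in $L^2$ when $z\ne0$.

Fix branches $\zeta_1,\dots,\zeta_n$ with $n\ge3$. Let $A\subset\mathcal B$ be the Borel set where they are defined, distinct, and give a minimal dependent family. It suffices to show that $\mathbb P(\xi\in A)=0$.

Suppose not. Let $E_l$ be the span of the first $l$ Hermite functions. The component of $\xi$ in $E_l$ has a density and is independent of the remainder. By Fubini's theorem and Lebesgue's density theorem, we can fix a realization $\xi\in A$ such that, for every $l$, the origin is a density point of $\{v\in E_l:\xi+v\in A\}$.

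Put $z_i=\zeta_i(\xi)$. Up to scaling there is exactly one relation $\sum c_iVf(z_i)=0$ valid for all $f\in L^2$, and every $c_i$ is nonzero. Fix $l$ so large that the vectors $(Vv(z_i))_i$, $v\in E_l$, fill the hyperplane given by this relation.

Given $v\in E_l$, choose $\varepsilon_j\downarrow0$ and $v_j\to v$ with $\xi+\varepsilon_jv_j\in A$. Along a subsequence, the corresponding normalized relations $c^{(j)}$ converge to a nonzero multiple of $c$.

Let $f\in L^2$, and suppose all derivatives of $Vf$ of order less than $m$ vanish at every $z_i$, where $m\ge2$. Let $p_i$ be the degree-$m$ Taylor term of $Vf$ at $z_i$, composed with $-dF(z_i)^{-1}$. Divide the identity
$$\sum_ic_i^{(j)}\,Vf\big(\zeta_i(\xi+\varepsilon_jv_j)\big)=0$$
by $\varepsilon_j^m$ and use (2). In the limit, $\sum c_ip_i(Vv(z_i))=0$.

So the functions $q_i(u)=c_ip_i(u/c_i)$ satisfy $\sum q_i(u_i)=0$ whenever $\sum u_i=0$. Because $n\ge3$,
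$$q_1(u+u')=-q_2(-u)-q_3(-u')=q_1(u)+q_1(u').$$
An additive function that is homogeneous of degree $m\ge2$ is zero. The same argument applies to every $q_i$.

By induction on $m$, the $3n$ linear conditions $Vf(z_i)=0$, $dVf(z_i)=0$ force $Vf$ to be flat at $z_1$. This is impossible, since the functions $t^k\pi(z_1)g$, $k\ge0$, are linearly independent. ∎

**Proposition 6.** *Let $(\xi,Y)$ be stationary, with $Y\subset Z$. Almost surely, for every $f\in K_Y$, the function $Vf$ is flat on every nontrivial block of $Y$.*

*Proof.* Discarding the trivial blocks only enlarges $K_Y$, so assume there are none. Every block is then infinite. Indeed, for a finite block $C$, Lemma 5 gives $R_C=\ell^2(C)$, so $C$ is trivial.

Let $\eta$ be conditionally a standard Gaussian on $K_Y$. Put $M_z(f)=dVf(z)\,dF(z)^{-1}$. If $z$ and $w$ lie in the same block, Lemma 3 shows that $M_z(\eta)$ and $M_w(\eta)$ have the same Hilbert–Schmidt norm. The conditional support of this Gaussian pair is $\{(M_z(f),M_w(f)):f\in K_Y\}$. Hence $\|M_z(f)\|_{HS}$ is constant on each block, for every $f\in K_Y$.

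For an integer $L$, call $w\in Y$ *good* if $\|dF(w)^{-1}\|\le L$. Almost surely no block has a finite nonzero number of good points. To see this, let each point of such a block divide a unit mass equally among the good points of the block. The expected mass sent from the unit square is finite. By stationarity it equals the expected mass received there. But every recipient receives infinite mass, so there are none.

Each block therefore contains a sequence $w\to\infty$ on which $dF(w)^{-1}$ is bounded. At a zero $w$ of $Vf$,
$$\partial_xVf(w)=\langle f,\pi(w)(-g')\rangle,\qquad\partial_\omega Vf(w)=\langle f,\pi(w)(2\pi itg)\rangle.\tag{4}$$
For $f\in L^2$ both expressions tend to $0$ as $w\to\infty$. Thus $M_z(f)=0$ for all $z\in Y$ and $f\in K_Y$.

So $dG=0$ on $Y$, and $G$ is flat on $Y$ by Lemma 4. The conditional variance of $\partial^\alpha G(z)$ is the squared norm of the functional $f\mapsto\partial^\alpha Vf(z)$ on $K_Y$. All these functionals therefore vanish. ∎

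A *strip* is a set $I\times\mathbb R$, where $I$ is a bounded open interval with rational endpoints. Proposition 6, analyticity on vertical lines and continuity give the following for every stationary $(\xi,Y)$ with $Y\subset Z$:

**(S)** *Almost surely, if every strip meets a nontrivial block of $Y$, then $K_Y=0$.*

**Proposition 7.** *Let $Y$ be a selection of intensity $\lambda\ge1$. Then $K_Y=0$ almost surely. If $\lambda>1$, then $Y$ is almost surely a single block.*

*Proof.* Consider the number of nontrivial blocks meeting $I\times\mathbb R$. By ergodicity under the vertical shift, it is almost surely constant. By invariance it depends only on $|I|$. Call it $\nu(|I|)$. The function $\nu$ is nondecreasing, and it is either identically zero or everywhere positive.

If $\nu\equiv0$, then $R_Y=\ell^2(Y)$, and (3) gives $\dim K_Y=2-2\lambda$. This forces $\lambda=1$ and $K_Y=0$. If $\nu>0$, then $K_Y=0$ by (S).

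Now let $\lambda>1$, so that $\nu>0$. We claim that one of the following holds:

* every strip meets infinitely many nontrivial blocks;
* every nontrivial block meets every strip.

Indeed, if $\nu$ is not identically infinite, it is finite and constant on some interval $(0,l_0)$. Two strips contained in a common strip of width less than $l_0$ then meet exactly the same nontrivial blocks. Chaining such strips gives the second alternative.

Colour the blocks red or blue by independent fair coins. Let $Y_1$ and $Y_2$ be the sets of red and blue points. Then $(\xi,Y_1,Y_2)$ is stationary. If $Y$ is not almost surely a single block, the invariant event
$$A=\{\text{some nontrivial block is red, and }Y_2\ne\emptyset\}$$
has positive probability.

In either alternative, almost surely on $A$ every strip meets a red nontrivial block. So $K_{Y_1}=0$ on $A$, by (S). Apply (3) under the invariant measure $\mathbb P(\cdot\mid A)$. It gives
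$$2\ge\dim R_Y=\dim R_{Y_1}+\dim R_{Y_2}=2+\dim R_{Y_2}.$$
This contradicts $Y_2\ne\emptyset$. ∎

**Proof of Theorem B(1).** The orthogonal complement of the system is $K_Y$, so the case $\lambda\ge1$ is Proposition 7. If $\lambda<1$, then (3) gives $\dim K_Y\ge2-2\lambda>0$. By the ergodic theorem, the ordinary trace of the projection onto $K_Y$ is almost surely infinite. ∎

## 6. Uniqueness and reconstruction

The next theorem takes the place of Hadamard factorization.

**Theorem 8.** *Let $Y$ be a selection of intensity greater than $1$. Suppose that $(\xi,\eta,Y)$ is stationary, that $\mathbb E\|\eta\|_{\mathcal B}^3<\infty$, and that $V\eta=0$ on $Y$. Then almost surely $\eta$ is a scalar multiple of $\xi$.*

*Proof.* The law of $(\xi,Y)$ is ergodic. So almost every ergodic component of the joint law satisfies the hypotheses, and we may assume that the joint law is ergodic.

By Proposition 7, $K_Y=0$ and $Y$ is a single block. By ergodicity under the vertical shift, $Y$ meets every strip. Lemma 3 shows that $a_z$ and $|b_z|$ do not depend on $z$. By (1) they are invariant random variables, hence constants. Replacing $\eta$ by $\eta-a\xi$, we may assume that $a=0$.

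If $b=0$, then $G=V\eta$ is flat on $Y$ by Lemma 4. So $G$ vanishes on a dense set of vertical lines, and $\eta=0$.

It remains to exclude $b\ne0$. Rescale $\eta$ so that $|b_z|=1$. Then
$$T=\{(h,k):Vk=b\,\overline{Vh}\text{ on }Y\},$$
and $T$ is invariant under both $(h,k)\mapsto(ih,-ik)$ and $(h,k)\mapsto(k,h)$.

*Step 1: $\Psi=|G|^2-|F|^2$ is flat on $Y$.*

Near $z\in Y$, use the complex coordinate $u=dF(z)(z'-z)$ for the variable point $z'$. Then
$$F=u+O(|u|^2),\qquad G=b_z\bar u+O(|u|^2).\tag{5}$$
Suppose that almost surely $\Psi=O(|u|^m)$ at every $z\in Y$, where $m\ge2$. This holds for $m=2$. Let $\Theta$ be the degree-$m$ Taylor term of $\Psi$ at $z$. We show that $\Theta=0$.

Take $(h,k)\in T$, and put $H=Vh$ and $H'=Vk$. Apply Proposition 2(2) to the equations $\partial^\alpha\Psi(\zeta(\xi))=0$ for $|\alpha|<m$. By (2), the zero moves with velocity $-H(z)$ in the coordinate $u$. We obtain
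$$\operatorname{Re}\big(G\overline{H'}-\bar FH-H(z)\,\partial_u\Theta\big)=O(|u|^m).$$
The first symmetry of $T$ multiplies the expression in parentheses by $i$. Hence
$$G\overline{H'}-\bar FH-H(z)\,\partial_u\Theta=O(|u|^m).\tag{6}$$
Apply (6) to $(k,h)$ and take complex conjugates:
$$\bar GH-F\overline{H'}-\overline{H'(z)}\,\partial_{\bar u}\Theta=O(|u|^m).\tag{7}$$

Multiply (6) by $F$ and (7) by $G$, and add. The terms $FG\overline{H'}$ cancel. Using (5) and $\overline{H'(z)}=\bar b_zH(z)$, the terms of degree $m$ give
$$0=H(z)\big(\Theta-u\,\partial_u\Theta-\bar u\,\partial_{\bar u}\Theta\big)=(1-m)H(z)\Theta .$$
By Proposition 2(1), we can choose $(h,k)$ with $H(z)\ne0$. So $\Theta=0$, which completes the induction.

*Step 2: a winding number.*

The function $\Psi$ is analytic on vertical lines, so Step 1 gives $|G|=|F|$ everywhere. In particular $G$ vanishes on all of $Z$. Apply Proposition 7 and Lemma 3 to the selection $Z$. They show that $a_z=0$ and $|b_z|=1$ on all of $Z$. Thus (5) holds at every zero, and
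$$q=G/\bar F$$
extends to a continuous map from $\mathbb R^2$ to the unit circle.

Almost surely the boundary of $[0,1]^2$ contains no zero, and there $|\nabla q|\le(|\nabla G|+|\nabla F|)/|F|$. We have $\mathbb E|F(z)|^{-3/2}=\Gamma(1/4)<\infty$. Hölder's inequality and the third-moment assumption show that the increment of $\arg q$ along each side is integrable.

By (1) and stationarity, $q(\cdot+n)$ has the same law as $e^{-4\pi in_1\omega}q$. So the expected rightward increments along the top and bottom sides agree. The expected upward increment along the right side equals that along the left side minus $4\pi$. The expected total increment around the square is therefore $-4\pi$.

But $q$ is continuous and nonzero on the whole square, so this total increment is $0$. The contradiction excludes $b\ne0$. ∎

**Proof of Theorem B(2).** Let $\xi$ and $\eta$ be conditionally independent copies given $Y$. The triple $(\xi,\eta,Y)$ is stationary, $\eta$ is a white noise, and $V\eta=0$ on $Y$. By Theorem 8, $\eta=a\xi$ for a random scalar $a$. The averages of $|V\xi(n)|^2$ and of $|V\eta(n)|^2$ over large squares of $\mathbb Z^2$ both tend to $1$, so $|a|=1$.

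Let $\tilde\xi$ be the unimodular multiple of $\xi$ with $\langle\tilde\xi,g\rangle>0$, and define $\tilde\eta$ in the same way. These two variables are conditionally independent given $Y$ and almost surely equal. Their conditional law is therefore a point mass. So $\tilde\xi$ is almost surely a Borel function of $Y$. ∎

**Proof of Theorem A.** We first show that $Z$ determines $\xi$. For non-Gaussian $g$ this is Theorem B(2), since $\rho>1$.

For Gaussian $g$ the statement is classical, and here is a short proof. Take a conditionally independent copy $\eta$ given $Z$. In a suitable linear complex coordinate, $V\eta/V\xi$ is a zero-free entire function. So $v=\log|V\eta/V\xi|$ is harmonic, and $\sup_z\mathbb E|v(z)|<\infty$. The gradient estimate on discs of radius $r$ gives $\mathbb E|\nabla v(z)|\le C/r$ for every $r$. Hence the quotient is constant, and we conclude as in the preceding proof.

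Finally, $Z(y)=Z(\xi+f/\sigma)$. By the Cameron–Martin theorem, the law of $\xi+f/\sigma$ is equivalent to that of $\xi$. So the same Borel map works for every $f$ and $\sigma$. ∎

**Proof of Theorem C(1).** Choose $p<1$ with $p\rho>1$. Let $Y$ keep each zero independently with probability $p$. By Theorem B(2), $\tilde\xi=\operatorname{Rec}_p(Y)$ almost surely, for a Borel map $\operatorname{Rec}_p$.

Given $\xi$ and $Y\setminus A$, the event $Y\cap A=\emptyset$ has probability $(1-p)^{\#(Z\cap A)}>0$. It follows that $\tilde\xi=\operatorname{Rec}_p(Y\setminus A)$ almost surely. The set $Y\setminus A$ is a function of $Z\setminus A$ and an independent sequence of coins. By Fubini's theorem, we may fix the coins. ∎

## 7. Only Gaussian windows give hyperuniform zeros

We prove Theorem C(2). Let $g$ be any non-Gaussian window.

Let $g_1$ and $g_2$ be the components of $-g'$ and $2\pi itg$ orthogonal to $g$. Put $V_jf(z)=\langle f,\pi(z)g_j\rangle$ and $\gamma_j=\langle\xi,g_j\rangle$. Let $f\in\mathcal S'$ be deterministic. By (4) and the Kac–Rice formula [AW, Theorem 6.2 and Proposition 6.5], the intensity of $Z(\xi+f)$ is
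$$\rho_f(z)=\frac1\pi e^{-|Vf(z)|^2}\,\mathbb E\left|\operatorname{Im}\Big((V_1f(z)+\gamma_1)\overline{(V_2f(z)+\gamma_2)}\Big)\right|.\tag{8}$$
This is a locally Lipschitz function of $(Vf,V_1f,V_2f)$, unchanged by a common phase factor. So $\rho_{\pi(w)f}=\rho_f(\cdot-w)$. For $h\in\mathcal S$, the expected excess of zeros
$$e(h)=\int_{\mathbb R^2}(\rho_h-\rho)$$
is an absolutely convergent integral.

*Step 1: it suffices to find $h\in\mathcal S$ with $e(h)\ne0$.*

This is a Cramér–Rao type argument. The density of the law of $\xi+\pi(w)h$ with respect to that of $\xi$ is
$$\mathcal L_w=\exp\big(2\operatorname{Re}\langle\xi,\pi(w)h\rangle-\|h\|_2^2\big).$$
The covariance of $\mathcal L_w$ and $\mathcal L_{w'}$ is $\exp(2\operatorname{Re}\langle\pi(w)h,\pi(w')h\rangle)-1$, which decreases rapidly in $w-w'$. Let $D_r$ be the disc of radius $r$, and put $\mathcal L=\int_{D_r}\mathcal L_w\,dw$. Then $\operatorname{Var}\mathcal L=O(r^2)$, while
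$$\operatorname{Cov}\big(\#(Z\cap D_r),\mathcal L\big)=\int_{D_r}\!\int_{D_r}(\rho_h(z-w)-\rho)\,dz\,dw=(e(h)+o(1))\,\pi r^2 .$$
If $e(h)\ne0$, the Cauchy–Schwarz inequality proves the theorem. Assume from now on that $e\equiv0$.

*Step 2: periodic signals then have a fixed number of zeros.*

For an integer $L\ge1$, a *periodization* is a distribution
$$f=\operatorname{Per}_L\varphi=\sum_{n\in\mathbb Z^2}\pi(Ln)\varphi,\qquad\varphi\in\mathcal S .$$
By (1), the zeros of $Vf$ can be viewed on the torus $\mathbb T_L=\mathbb R^2/L\mathbb Z^2$.

Let $h_m$ be the partial sum over $n\in[-m,m]^2$. The three transforms of $h_m$ in (8) are uniformly bounded. They approach those of $f$ inside $[-Lm,Lm]^2$ and zero outside it, rapidly in the distance to the boundary. Therefore
$$0=\lim_{m\to\infty}\frac{e(h_m)}{(2m+1)^2}=\int_{\mathbb T_L}(\rho_f-\rho).$$

Suppose all zeros of $Vf$ are nondegenerate. Apply this identity to $sf$ and let $s\to\infty$. Away from the zeros, $\rho_{sf}$ tends uniformly to $0$. Near a zero $z_0$, substitute $z=z_0+w/s$ in (8). By dominated convergence, the contribution of $z_0$ tends to
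$$\frac1\pi\int e^{-|dVf(z_0)w|^2}\,|\det dVf(z_0)|\,dw=1 .$$
So every periodization with only nondegenerate zeros has exactly $\rho L^2$ zeros on $\mathbb T_L$. We contradict this by creating a pair of zeros.

*Step 3: a fold exists.*

Let $\mathcal S_0=\{\varphi\in\mathcal S:\varphi\perp g,\ \varphi\perp tg\}$. This is the set of $\varphi$ with $V\varphi(0)=\partial_\omega V\varphi(0)=0$. A transform satisfying these two equations has a *fold* at $0$ if its derivatives $\partial_x$ and $\partial_\omega^2$ at $0$ are linearly independent over $\mathbb R$. We need two facts.

(a) *Some $\varphi_*\in\mathcal S_0$ gives a fold at $0$.* Otherwise $\langle\varphi,g'\rangle$ is real on the nonempty complex affine space $\{\varphi\in\mathcal S_0:\langle\varphi,t^2g\rangle=1\}$. It is then a real constant $\kappa$ there, so $g'=(\kappa t^2+\alpha t+\beta)g$ for some $\alpha,\beta\in\mathbb C$. Boundedness of $g$ forces $\kappa=0$, and then $g$ is Gaussian.

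(b) *For every $z\ne0$, some $\varphi\in\mathcal S_0$ has $V\varphi(z)\ne0$.* Otherwise $\pi(z)g=(\alpha+\beta t)g$. Here $\beta\ne0$, because $\pi(z)$ has no eigenvector. If $x=0$, then $e^{2\pi i\omega t}=\alpha+\beta t$ on an interval, which is impossible. If $x\ne0$, then
$$|g(t-kx)|=|g(t)|\prod_{0\le j<k}|\alpha+\beta(t-jx)|$$
is unbounded in $k$ for a suitable $t$, which is also impossible.

*Step 4: transfer to the torus.*

Fix $\psi_0,\psi_1\in\mathcal S$ dual to the functionals $V\varphi(0)$ and $\partial_\omega V\varphi(0)$. For large $L$ and $\varphi\in\mathcal S$, put
$$\varphi^L=\operatorname{Per}_L(\varphi-c_0\psi_0-c_1\psi_1),$$
with $c_0,c_1$ chosen so that both functionals vanish on $\varphi^L$. If $\varphi\in\mathcal S_0$, then $V\varphi^L\to V\varphi$ locally in $C^\infty$ as $L\to\infty$.

For large $L$, finitely many of the $V\varphi^L$ have no common zero on $\mathbb T_L\setminus\{0\}$. We check this in three regions, with $\delta$ small and $r_0$ large.

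* On $|z|\le\delta$, fact (a) and Taylor's formula give $|V\varphi_*^L|\ge c(|x|+\omega^2)$, uniformly in large $L$.
* On $\delta\le|z|\le r_0$, use fact (b) and compactness.
* For $z\in[-L/2,L/2]^2$ with $|z|\ge r_0$, take $\varphi=\pi(z)g$. Then $c_0,c_1$ are small and $V\varphi^L(z)$ is close to $1$. By compactness, finitely many such $\varphi$ suffice.

Apply Sard's theorem to the complex span of these finitely many periodizations. Almost every $f$ in the span has only nondegenerate zeros on $\mathbb T_L\setminus\{0\}$. Choose such an $f$ close to $\varphi_*^L$, so that it has a fold at $0$. Choose also a periodization $\psi$ with $V\psi(0)=\partial_\omega^2Vf(0)$. Near the origin,
$$V(f\pm\varepsilon\psi)=\partial_xVf(0)\,x+\partial_\omega^2Vf(0)\Big(\frac{\omega^2}2\pm\varepsilon\Big)+O\big(|x||z|+|\omega|^3+\varepsilon|z|\big).$$
This is a fold bifurcation. For small $\varepsilon>0$, the plus sign gives no zero near $0$, and the minus sign gives two nondegenerate zeros. All other zeros persist and remain nondegenerate, and no others appear.

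The two periodizations $f\pm\varepsilon\psi$ thus have only nondegenerate zeros, and their numbers of zeros differ by two. This contradicts Step 2 and proves Theorem C(2). ∎
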